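\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\dm}{d_{\mathrm m}}
\newcommand{\ds}{d_{\mathrm s}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
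\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The martingale dimension of diffusions]{The martingale dimension of resistance forms and of sub-Gaussian diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The martingale dimension $\dm$ of a symmetric diffusion is the number of martingales needed to represent all the others as stochastic integrals. Using self-similarity, Hino showed that $\dm=1$ on post-critically finite fractals, and that $\dm$ is at most the spectral dimension $\ds$ on Sierpi\'nski carpets. We prove that neither result depends on self-similarity. First, $\dm=1$ for every nonzero strongly local regular Dirichlet form whose points have positive capacity, and in particular for every local regular resistance form. Second, $\dm\leq\max\{1,\ds\}$ for every diffusion on an Ahlfors regular space with sub-Gaussian heat kernel estimates.
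\end{abstract}

\maketitle

\section{Introduction}

Every square-integrable martingale of Brownian motion in $\R^n$ is a sum of $n$ stochastic integrals against the coordinate processes. The \emph{martingale dimension} $\dm$ of a symmetric diffusion is the least number of martingale additive functionals that can play the role of the coordinates. It is also the largest rank of the measurable cotangent bundle of the associated Dirichlet form \cite{Hin10}. On fractals it can be far smaller than the Hausdorff dimension. Kusuoka \cite{Kus89} discovered that $\dm=1$ on the Sierpi\'nski gasket in every ambient dimension, and Hino \cite{Hin08} extended this to nested fractals.

In \cite{Hin13}, Hino proved that $\dm=1$ for the self-similar resistance forms on post-critically finite sets. He also proved that $\dm\leq\ds$ on generalised Sierpi\'nski carpets, where the \emph{spectral dimension} $\ds$ is defined by the short-time behaviour $p_t(x,x)\asymp t^{-\ds/2}$ of the heat kernel. Both proofs blow up harmonic functions by means of the self-similar structure. The statements, however, make sense in much greater generality, which leads to the following problem.

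\begin{question}\label{q:main}
Does every local resistance form have martingale dimension one? Does Hino's bound by the spectral dimension hold for every diffusion with sub-Gaussian heat kernel estimates?
\end{question}

There has been recent progress on both parts. Murugan \cite{Mur25} identified $\dm$ with the dimension of Cheeger's differentiable structure when the heat kernel is Gaussian. Eriksson-Bique and Murugan \cite{EBM25} proved the energy image density conjecture of Bouleau and Hirsch, and deduced that $\dm$ is finite under sub-Gaussian estimates. Hino \cite{Hin25} obtained $\dm=1$ under a balance condition between energy measures and relative capacities, which covers inhomogeneous Sierpi\'nski gaskets. To the best of our knowledge, both parts of Question~\ref{q:main} have remained open in general.

We answer both parts affirmatively. The first answer requires no doubling property and no heat kernel estimate.

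\begin{mainthm}[Theorem~\ref{thm:polar} and Corollary~\ref{cor:resistance}]\label{thm:A}
Let $(\E,\F)$ be a nonzero strongly local regular Dirichlet form. If every point has positive capacity, then $\dm=1$. In particular, every local regular resistance form has martingale dimension one.
\end{mainthm}

What we prove is a pointwise statement about arbitrary strongly local forms: almost every point at which the cotangent space has dimension at least two is polar.

The second answer is stated for a general space-time scaling $\Psi$. The Poincar\'e and cutoff Sobolev inequalities that appear in it are recalled in Definition~\ref{def:hyp}.

\begin{mainthm}[Theorem~\ref{thm:spectral}]\label{thm:B}
Let $(\E,\F)$ be a strongly local regular Dirichlet form on $L^2(X,m)$, where $X$ is a proper metric space. Suppose that, at small scales, it satisfies the Poincar\'e and cutoff Sobolev inequalities with scale function $\Psi$, and that
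\[
\frac{m(B(x,R))}{m(B(x,r))}\leq C\left(\frac{\Psi(R)}{\Psi(r)}\right)^{D/2}\qquad (r\leq R).
\]
Then $\dm\leq\max\{1,D\}$.
\end{mainthm}

Sub-Gaussian heat kernel estimates imply these two inequalities, so we obtain Hino's bound in the following form.

\begin{maincor}[Corollary~\ref{cor:HK}]\label{cor:C}
Suppose that $m$ is Ahlfors $\alpha$-regular and that the heat kernel satisfies sub-Gaussian estimates with walk dimension $\beta$. Then $\dm\leq\max\{1,\ds\}$, where $\ds=2\alpha/\beta$.
\end{maincor}

Both proofs transport the problem to Euclidean space by a map $f\colon X\to\R^n$ whose energy matrix has full rank. For Theorem~\ref{thm:A}, we combine energy image density in the plane with the observation that almost every fibre of $f$ is polar. We need only a special case of the theorem of \cite{EBM25}, and we include a short proof of it based on an inequality of Serre \cite{Ser18}.

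For Theorem~\ref{thm:B}, we follow Hino \cite{Hin13} in blowing up to a situation where the energy matrix is scalar, and in applying the Euclidean Sobolev inequality to the square root of the image density. We replace self-similarity by a pigeonhole choice of balls, and we take limits only of measures on $\R^n$. No tangent space or limiting Dirichlet form has to be constructed. In the limit we obtain a Nash inequality of dimension $D$ on $\R^n$, and show that this is impossible when $n>D$.

\begin{rem}
Brownian motion in $\R^n$ has $\dm=\ds=n$, so Corollary~\ref{cor:C} is sharp. The case $n=2$ shows that positive capacity of points cannot be weakened to recurrence in Theorem~\ref{thm:A}. When $\ds\geq2$, our results bound $\dm$ but do not determine it.
\end{rem}

We leave open the case of equality.

\begin{question}
In Corollary~\ref{cor:C}, suppose that $X$ is geodesic and that $\dm=\ds\geq3$. Must $\beta=2$?
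\end{question}

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} collects the facts about energy measures and martingale dimension that we use. In Section~\ref{sec:images}, we compute the divergence of the image of an energy matrix and derive energy image density in the plane. Theorem~\ref{thm:A} is proved in Section~\ref{sec:capacity}. Theorem~\ref{thm:B} and Corollary~\ref{cor:C} are proved in Section~\ref{sec:spectral}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Energy measures}

Throughout, $X$ is a locally compact separable metric space, $m$ is a Radon measure of full support, and $(\E,\F)$ is a strongly local regular Dirichlet form on the real space $L^2(X,m)$. Our reference is \cite{FOT11}. We write $\E(u)=\E(u,u)$ and $\E_1(u)=\E(u)+\|u\|_2^2$. Elements of $\F$ are always represented by quasi-continuous Borel functions. By \cite[Lemmas 2.1.6 and 2.2.7]{FOT11}, the capacity satisfies
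\begin{align}
\Capa\{|u|>t\}&\leq t^{-2}\E_1(u) &&(u\in\F,\ t>0),\label{eq:cap1}\\
\Capa(K)&=\inf\{\E_1(u):u\in\F\cap C_c(X),\ u|_K\geq1\} &&(K\text{ compact}).\label{eq:cap2}
\end{align}

The \emph{energy measures} $\Gamma(u,v)$ are finite signed measures, symmetric and bilinear in $u,v\in\F$, with $\Gamma(u):=\Gamma(u,u)\geq0$ and $\Gamma(u,v)(X)=\E(u,v)$. They do not charge sets of capacity zero, and $\Gamma(u)$ vanishes on any open set on which $u$ is constant. We extend $\Gamma$ to $\F+\R$ by ignoring additive constants. The following rules are proved in \cite[Section 3.2]{FOT11}.
\begin{enumerate}[label=(\arabic*)]
\item For Borel functions $a$ and $b$,
\[
\int|ab|\,d|\Gamma(u,v)|\leq\Big(\int a^2\,d\Gamma(u)\Big)^{1/2}\Big(\int b^2\,d\Gamma(v)\Big)^{1/2}.
\]
\item If $u,w\in\F$ are bounded, then $uw\in\F$ and $\Gamma(uw,v)=u\,\Gamma(w,v)+w\,\Gamma(u,v)$.
\item If $f\in\F^n$ and $\varphi\in C^1(\R^n)$ has bounded gradient, then $\varphi(f)-\varphi(0)\in\F$ and $\Gamma(\varphi(f),v)=\sum_j\partial_j\varphi(f)\,\Gamma(f_j,v)$.
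\end{enumerate}

\subsection{Martingale dimension}

For $f=(f_1,\dots,f_n)\in\F^n$, put
\[
\mu_f=\sum_{i=1}^n\Gamma(f_i),\qquad
\gamma_f=\left(\frac{d\Gamma(f_i,f_j)}{d\mu_f}\right)_{i,j=1}^n.
\]
The matrix $\gamma_f$ is positive semidefinite with trace one, $\mu_f$-almost everywhere. Hence the chain rule gives
\begin{equation}\label{eq:chain}
\Gamma(\varphi(f))\leq|\nabla\varphi(f)|^2\mu_f.
\end{equation}

\begin{defn}\label{def:dm}
We say that $f\in\F^n$ has \emph{full rank} on a Borel set $S$ if
\[
\mu_f\big(S\cap\{\det\gamma_f>0\}\big)>0.
\]
The \emph{martingale dimension} $\dm$ is the supremum of the integers $n$ for which some $f\in\F^n$ has full rank on $X$.
\end{defn}

This is Hino's \emph{index} of $(\E,\F)$. By \cite[Theorem 3.4]{Hin10}, it equals the AF-martingale dimension of the associated diffusion, which is the quantity described in the introduction. If $f$ has full rank on $S$, then so does every subtuple of $f$. Also, $\dm\geq1$ unless $\E=0$.

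Let $\D$ be the image of $L^2\cap L^\infty$ under the resolvent $G_1$. This is a linear subspace of $\F$. It is $\E_1$-dense, because $\E_1(G_1g,v)=\int gv\,dm$. Every $u=G_1g\in\D$ is bounded, and the bounded function $h=g-u$ satisfies
\begin{equation}\label{eq:generator}
\E(u,v)=\int hv\,dm\qquad(v\in\F).
\end{equation}

\begin{lem}\label{lem:dense}
If some element of $\F^n$ has full rank on $S$, then so does some element of $\D^n$.
\end{lem}

\begin{proof}
Let $f$ have full rank on $S$, and let $f^k\in\D^n$ converge to $f$. By the Cauchy--Schwarz inequality, $\Gamma(f^k_i,f^k_j)\to\Gamma(f_i,f_j)$ in total variation. Choose a finite measure $\lambda$ that dominates $\mu_f$ and all the $\mu_{f^k}$. The matrices of densities with respect to $\lambda$ converge in $L^1(\lambda)$, so their determinants converge in measure. For large $k$, the determinant belonging to $f^k$ is therefore positive on a subset of $S$ of positive $\lambda$-measure. On this subset $\mu_{f^k}$ has positive density.
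\end{proof}

\subsection{Poincar\'e and cutoff Sobolev inequalities}

A \emph{scale function} is an increasing homeomorphism $\Psi$ of $(0,\infty)$ such that, for some $0<\beta_0\leq\beta_1$ and $C\geq1$,
\[
C^{-1}(R/r)^{\beta_0}\leq\Psi(R)/\Psi(r)\leq C(R/r)^{\beta_1}\qquad(r\leq R).
\]
For an open ball $B=B(x,r)$, we write $aB=B(x,ar)$, and $u_B$ denotes the $m$-average of $u$ over $B$.

\begin{defn}\label{def:hyp}
Let $X$ be \emph{proper}, meaning that its closed balls are compact. Each condition below asks for constants $C,A\geq1$ and $r_0>0$ such that the stated property holds for all $x\in X$ and $0<r\leq R\leq r_0$, where $B=B(x,r)$.
\begin{enumerate}[leftmargin=3.5em]
\item[$(\mathrm V_D)$] $m(B(x,R))\leq C\,(\Psi(R)/\Psi(r))^{D/2}\,m(B)$.
\item[(PI)] For all $u\in\F$,
\[
\int_B|u-u_B|^2\,dm\leq C\Psi(r)\,\Gamma(u)(AB).
\]
\item[(CS)] There is $\chi\in\F$ with $0\leq\chi\leq1$, equal to $1$ on $B$ and to $0$ outside $2B$, such that for all $u\in\F$,
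\[
\int u^2\,d\Gamma(\chi)\leq\frac18\int\chi^2\,d\Gamma(u)+\frac{C}{\Psi(r)}\int_{2B}u^2\,dm.
\]
\end{enumerate}
\end{defn}

We call $\chi$ a \emph{cutoff function for $B$}. By locality, (PI) and (CS) extend to $u\in\F+\R$. Taking $u=1$ in (CS) gives
\begin{equation}\label{eq:cutoff}
\E(\chi)\leq C\,m(2B)/\Psi(r).
\end{equation}
Condition $(\mathrm V_D)$ makes $m$ doubling at small scales. Consequently, for fixed $a$ and small $r$, the balls of radius $ar$ centred at the points of an $r$-separated set have bounded overlap.

\section{Images of energy measures}\label{sec:images}

The following identity says that the image of the energy matrix of $f\in\D^n$, after localisation, is a matrix-valued measure whose divergence is a measure.

\begin{lem}\label{lem:div}
Let $f\in\D^n$, and let $h_i$ be associated with $f_i$ as in \eqref{eq:generator}. Let $\chi\in\F$ be bounded with compact support, and let $\varphi\in C^1(\R^n)$ have bounded gradient. Then, for each $i$,
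\begin{equation}\label{eq:div}
\sum_j\int\chi^2\,\partial_j\varphi(f)\,d\Gamma(f_i,f_j)
=\int\chi^2\varphi(f)\,h_i\,dm-2\int\chi\,\varphi(f)\,d\Gamma(f_i,\chi).
\end{equation}
\end{lem}

\begin{proof}
The function $v=\chi^2\varphi(f)$ lies in $\F$. Expand $\E(f_i,v)=\Gamma(f_i,v)(X)$ by the Leibniz and chain rules, and compare with \eqref{eq:generator}.
\end{proof}

Next we need the planar case of Serre's compensated integrability inequality \cite{Ser18}. We recall his optimal transport argument, since it is short.

\begin{lem}[Serre]\label{lem:serre}
Let $T$ be a smooth, compactly supported field of symmetric positive semidefinite matrices on $\R^2$, and let $\dv T$ be its row-wise divergence. Then
\[
\int\det T\leq\frac1{4\pi}\Big(\int|\dv T|\Big)^2.
\]
\end{lem}

\begin{proof}
We may write $\int\det T=\pi\rho^2$ with $\rho>0$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil03}, there is a convex function $w$ on $\R^2$ with $|\nabla w|\leq\rho$ whose gradient pushes $\det T\,dy$ to Lebesgue measure on the disc of radius $\rho$. Its pointwise Hessian satisfies $\det\nabla^2w=\det T$ almost everywhere on $\{\det T>0\}$. The arithmetic--geometric mean inequality gives $\det T\leq\frac12\tr(T\,\nabla^2w)$ almost everywhere. The distributional Hessian of a convex function dominates its pointwise Hessian, so
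\[
\pi\rho^2\leq-\frac12\int\dv T\cdot\nabla w\leq\frac\rho2\int|\dv T|.\qedhere
\]
\end{proof}

From now on, $\eta_\varepsilon$ denotes a standard nonnegative, compactly supported mollifier. The absolute continuity in the next proposition is a special case of the theorem of Eriksson-Bique and Murugan \cite{EBM25}.

\begin{prop}\label{prop:EID}
Let $f\in\D^2$ and $\chi\in\F\cap C_c(X)$. Then the measure
\[
J=f_*\big(\chi^2(\det\gamma_f)^{1/2}\mu_f\big)
\]
on $\R^2$ is absolutely continuous with respect to Lebesgue measure.
\end{prop}

\begin{proof}
The matrix-valued measure $\sigma=f_*(\chi^2\gamma_f\,\mu_f)$ has compact support, since $f$ is bounded. By Lemma~\ref{lem:div}, $\dv\sigma$ is a finite vector measure. We have
\[
(\sigma*\eta_\varepsilon)(y)=\int\eta_\varepsilon(y-f)\,\chi^2\,\gamma_f\,d\mu_f.
\]
The function $\det^{1/2}$ is concave and homogeneous of degree one on positive semidefinite $2\times2$ matrices. Jensen's inequality therefore gives $\det(\sigma*\eta_\varepsilon)^{1/2}\geq J*\eta_\varepsilon$. By Lemma~\ref{lem:serre},
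\[
\|J*\eta_\varepsilon\|_{L^2}^2\leq\frac1{4\pi}\big(|\dv\sigma|(\R^2)\big)^2.
\]
Letting $\varepsilon\to0$ shows that $J$ has a density in $L^2(\R^2)$.
\end{proof}

\section{Points of positive capacity}\label{sec:capacity}

Points of the plane have capacity zero. The next lemma transfers this fact to almost every fibre of a finite-energy map into the plane.

\begin{lem}\label{lem:fibres}
Let $f\in\D^2$ and $\chi\in\F\cap C_c(X)$. There is a Lebesgue-null Borel set $N\subseteq\R^2$ such that $\{\chi=1\}\cap f^{-1}(y)$ has capacity zero for every $y\notin N$.
\end{lem}

\begin{proof}
Consider the finite measure $\lambda=f_*\big(\chi^2\mu_f+\Gamma(\chi)+\chi^2m\big)$ on $\R^2$, and put
\[
c(y)=\sup_{r>0}r^{-2}\lambda(B(y,r)).
\]
By the Hardy--Littlewood maximal inequality, $N=\{c=\infty\}$ is null. Fix $y\notin N$.

Choose $\psi\in C_c^\infty(B(0,1))$ with $0\leq\psi\leq1$ and $\psi=1$ on $B(0,1/2)$, and set
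\[
\varphi_k(z)=\frac1k\sum_{j=k+1}^{2k}\psi\big(2^j(z-y)\big).
\]
Then $\varphi_k(y)=1$. The gradients of the summands are nonzero on pairwise disjoint annuli, so
\[
\int|\nabla\varphi_k|^2\,d\lambda\leq\frac{\|\nabla\psi\|_\infty^2\,c(y)}{k},
\qquad
\int\varphi_k^2\,d\lambda\leq4^{-k}c(y).
\]
The function $u_k=\chi\,\varphi_k(f)$ is a quasi-continuous element of $\F$, and it equals $1$ on $\{\chi=1\}\cap f^{-1}(y)$. By the Leibniz rule and \eqref{eq:chain},
\[
\E_1(u_k)\leq2\int\big(|\nabla\varphi_k|^2+\varphi_k^2\big)\,d\lambda\longrightarrow0.
\]
The conclusion follows from \eqref{eq:cap1}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}

Let $S=\{x\in X:\Capa\{x\}>0\}$. The capacity of a point is the infimum of the capacities of its open neighbourhoods. Hence $x\mapsto\Capa\{x\}$ is upper semicontinuous, and $S$ is a Borel set.

\begin{thm}\label{thm:polar}
For every $f\in\F^2$, we have $\det\gamma_f=0$ at $\mu_f$-almost every point of $S$. In particular, if $S=X$ and $\E\neq0$, then $\dm=1$.
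\end{thm}

\begin{proof}
Suppose not. By Lemma~\ref{lem:dense}, some $f\in\D^2$ has full rank on $S$. Choose a compact set $K$ such that
\[
\int_{S\cap K}(\det\gamma_f)^{1/2}\,d\mu_f>0.
\]
By regularity, there is $\chi\in\F\cap C_c(X)$ equal to $1$ on $K$. Let $N$ be the null set of Lemma~\ref{lem:fibres}. A set of capacity zero contains no point of $S$, so $f(S\cap K)\subseteq N$. The measure $J$ of Proposition~\ref{prop:EID} then satisfies $J(N)>0$, which contradicts its absolute continuity.
\end{proof}

We refer to Kigami \cite{Kig12} for resistance forms. Consider a regular resistance form on a set $X$ with at least two points, and assume that $X$ is separable and locally compact for the resistance metric $R$. Let $m$ be a Borel measure that is finite and positive on balls. By \cite[Theorem 9.4]{Kig12}, the $\E_1$-closure of the compactly supported functions in the domain is a regular Dirichlet form on $L^2(X,m)$. We call the resistance form \emph{local} if this Dirichlet form is strongly local.

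\begin{cor}\label{cor:resistance}
Every local regular resistance form has martingale dimension one.
\end{cor}

\begin{proof}
For $u\in\F\cap C_c(X)$, we have $|u(x)-u(y)|^2\leq R(x,y)\,\E(u)$. Averaging over $y\in B(x,1)$ gives
\[
|u(x)|^2\leq2\,\E(u)+\frac{2\|u\|_2^2}{m(B(x,1))}.
\]
By \eqref{eq:cap2}, every point has positive capacity. The form is nonzero because $X$ has at least two points, so Theorem~\ref{thm:polar} applies.
\end{proof}

\section{The bound by the spectral dimension}\label{sec:spectral}

The goal of this section is the following theorem.

\begin{thm}\label{thm:spectral}
Suppose that $X$ is proper and that $(\mathrm V_D)$, \textup{(PI)} and \textup{(CS)} hold. Then $\dm\leq\max\{1,D\}$.
\end{thm}

\begin{conv}
We assume these hypotheses until the end of the proof. All balls are taken small enough for them to apply, and for the bounded overlap property to hold. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the balls, on the test functions, or on the parameters $k,s,t,L,\varepsilon,\tau$ introduced below.
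\end{conv}

\subsection{Two consequences of the Poincar\'e inequality}

The first lemma settles the case $D<2$.

\begin{lem}\label{lem:small}
If $D<2$, then every point has positive capacity, and hence $\dm\leq1$.
\end{lem}

\begin{proof}
Fix $x\in X$, and let $r_j=2^{-j}r_0$ and $B_j=B(x,r_j)$. For $u\in\F\cap C_c(X)$, conditions (PI) and $(\mathrm V_D)$ give
\[
|u_{B_j}-u_{B_{j+1}}|^2\leq C\,\frac{\Psi(r_j)}{m(B_j)}\,\E(u)\leq C_x\,\Psi(r_j)^{1-D/2}\,\E(u),
\]
with $C_x$ depending on $x$. The numbers $\Psi(r_j)$ decay geometrically, and $u_{B_j}\to u(x)$. Summing the square roots shows that $|u(x)|^2$ is at most a constant multiple of $\E_1(u)$. Now apply \eqref{eq:cap2} and Theorem~\ref{thm:polar}.
\end{proof}

The second lemma is a local Nash inequality, obtained by the usual covering argument (compare \cite{SC02}). For a ball $B$ of radius $\rho$, introduce the normalised measure and energy
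\[
m_B=\frac{m}{m(B)},\qquad\Gamma_B=\frac{\Psi(\rho)}{m(B)}\,\Gamma.
\]

\begin{lem}\label{lem:nash}
For all $u\in\F+\R$ and $0<s\leq1$,
\begin{equation}\label{eq:nash}
\int_{2B}u^2\,dm_B\leq Cs\,\Gamma_B(u)(3AB)+Cs^{-D/2}\Big(\int_{3B}|u|\,dm_B\Big)^2.
\end{equation}
\end{lem}

\begin{proof}
Choose $r\leq\rho$ with $\Psi(r)=s\Psi(\rho)$. Let $\{z_j\}$ be a maximal $r$-separated subset of $2B$, and put $U_j=B(z_j,r)$. The balls $U_j$ cover $2B$ and lie in $3B$. The balls $AU_j$ lie in $3AB$ and have bounded overlap. Since $B\subseteq B(z_j,3\rho)$, condition $(\mathrm V_D)$ gives $m_B(U_j)\geq cs^{D/2}$. By (PI),
\begin{align*}
\int_{U_j}u^2\,dm_B&=\int_{U_j}|u-u_{U_j}|^2\,dm_B+\frac1{m_B(U_j)}\Big(\int_{U_j}u\,dm_B\Big)^2\\
&\leq Cs\,\Gamma_B(u)(AU_j)+Cs^{-D/2}\Big(\int_{U_j}|u|\,dm_B\Big)^2.
\end{align*}
Sum over $j$, using that $\sum a_j^2\leq(\sum a_j)^2$ for nonnegative $a_j$.
\end{proof}

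\subsection{The proof of Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
By Lemma~\ref{lem:small}, we may assume that $D\geq2$. Suppose that $\dm>D$. By Lemma~\ref{lem:dense}, there are an integer $n>D$ and a map $f\in\D^n$ of full rank on $X$. Note that $n\geq3$.

The $\mu_f$-essential range of $\gamma_f$ contains a positive definite matrix $\gamma_0$. Replace $f$ by $\gamma_0^{-1/2}f$. This changes $\mu_f$ to an equivalent measure, and puts the scalar matrix $I/n$ in the essential range of $\gamma_f$. Write $\mu=\mu_f$ and $\gamma=\gamma_f$, and let $h=(h_1,\dots,h_n)$ be given by \eqref{eq:generator}. We use the operator norm on matrices, so that $|\gamma-I/n|\leq1$.

\begin{step}[Choosing the balls]
We claim that for every $k\geq1$ there is an arbitrarily small ball $B$, of radius $\rho$ say, such that
\begin{equation}\label{eq:good}
\mu(6AB)+k\int_{6AB}|\gamma-I/n|\,d\mu+k\,\Psi(\rho)\,m(B)\leq C\mu(B).
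\end{equation}

Choose a compact set $K\subseteq\{|\gamma-I/n|<1/k\}$ with $\mu(K)>0$. Choose also a relatively compact open set $U\supseteq K$ with $\mu(U\smallsetminus K)\leq\mu(K)/k$. Then
\[
\mu(U)\leq2\mu(K),\qquad k\int_U|\gamma-I/n|\,d\mu\leq2\mu(K).
\]
Take $\rho$ so small that $k\Psi(\rho)m(U)\leq\mu(K)$ and the $6A\rho$-neighbourhood of $K$ lies in $U$. Consider the balls $B$ of radius $\rho$ centred at the points of a maximal $\rho$-separated subset of $K$. They cover $K$, and their dilates $6AB$ have overlap at most some constant $N_0$. The left-hand sides of \eqref{eq:good} for these balls therefore add up to at most
\[
5N_0\,\mu(K)\leq5N_0\sum_B\mu(B).
\]
So one of them satisfies \eqref{eq:good} with $C=5N_0$. We call it $B_k$ and denote its radius by $\rho_k$. Since $m(B_k)>0$, the inequality forces $\mu(B_k)>0$.
\end{step}

\begin{step}[Rescaling]
Put $m_k=m_{B_k}$ and $\Gamma_k=\Gamma_{B_k}$, and define
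\[
a_k=\left(\frac{\Psi(\rho_k)\,\mu(B_k)}{m(B_k)}\right)^{1/2},\qquad
f^k=\frac{f-f_{3B_k}}{a_k},\qquad
h^k=\frac{\Psi(\rho_k)}{a_k}\,h,\qquad
\mu_k=\frac{\mu}{\mu(B_k)}.
\]
Then $\Gamma_k(f^k_i,f^k_j)=\gamma_{ij}\,\mu_k$. After a change of variables in $\varphi$, the identity \eqref{eq:div} holds with $(f^k,h^k,\Gamma_k,m_k)$ in place of $(f,h,\Gamma,m)$. We have
\[
\Psi(\rho_k)/a_k=\big(\Psi(\rho_k)\,m(B_k)/\mu(B_k)\big)^{1/2}.
\]
Thus \eqref{eq:good} gives
\begin{equation}\label{eq:normalised}
\mu_k(B_k)=1,\quad\mu_k(6AB_k)\leq C,\quad
\int_{6AB_k}|\gamma-I/n|\,d\mu_k\to0,\quad\|h^k\|_\infty\to0.
\end{equation}
Moreover, $m_k(6AB_k)\leq C$ by doubling. Condition (PI) on the ball $3B_k$ reads
\begin{equation}\label{eq:PIk}
\int_{3B_k}|u-u_{3B_k}|^2\,dm_k\leq C\,\Gamma_k(u)(3AB_k),
\end{equation}
and in particular
\begin{equation}\label{eq:second}
\int_{3B_k}|f^k|^2\,dm_k\leq C.
\end{equation}

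We next show that $f^k$ does not degenerate. Let $\chi$ be a cutoff function for $B_k$, and apply the rescaled identity \eqref{eq:div} with $\varphi(y)=y_i$. The term containing $h^k$ tends to zero by \eqref{eq:normalised} and \eqref{eq:second}. Using the Cauchy--Schwarz inequality and then (CS), we obtain
\begin{align*}
\int\chi^2\,d\Gamma_k(f^k_i)
&\leq o(1)+\frac12\int\chi^2\,d\Gamma_k(f^k_i)+2\int(f^k_i)^2\,d\Gamma_k(\chi)\\
&\leq o(1)+\frac34\int\chi^2\,d\Gamma_k(f^k_i)+C\int_{2B_k}(f^k_i)^2\,dm_k.
\end{align*}
Sum over $i$ and apply \eqref{eq:nash} to each $f^k_i$. This gives
\[
1=\mu_k(B_k)\leq o(1)+Cs+Cs^{-D/2}\Big(\int_{3B_k}|f^k|\,dm_k\Big)^2
\]
for every $s\in(0,1]$. Fixing $s$ small, we conclude that for all large $k$,
\begin{equation}\label{eq:first}
\int_{3B_k}|f^k|\,dm_k\geq c.
\end{equation}
\end{step}

\begin{step}[Limit measures on $\R^n$]
Let $\chi_k$ be a cutoff function for $3AB_k$. By \eqref{eq:cutoff}, we have $\Gamma_k(\chi_k)(X)\leq C$. The four measures
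\begin{align*}
M_k&=f^k_*(m_k|_{3B_k}), & M_k'&=f^k_*(m_k|_{2B_k}),\\
\Theta_k&=f^k_*(\chi_k^2\,\mu_k), & \Lambda_k&=f^k_*\big(\Gamma_k(\chi_k)\big)
\end{align*}
on $\R^n$ have uniformly bounded masses. Passing to a subsequence, we may assume that they converge vaguely to finite measures $M$, $M'$, $\Theta$ and $\Lambda$.

By \eqref{eq:second}, the second moments of $M_k$ and $M_k'$ are bounded. Hence their total masses and first moments converge as well. Together with \eqref{eq:first}, this gives
\[
M'\leq M,\qquad M'(\R^n)\geq1,\qquad\int y\,dM=0,\qquad\int|y|\,dM>0.
\]
In particular, $M$ is not concentrated at a single point.

Put $q=n/(n-2)$. We claim that $\Theta=\theta\,dy$ for some $\theta\in L^q(\R^n)$. Apply the rescaled identity \eqref{eq:div} with $\chi=\chi_k$ and $\varphi\in C_c^\infty(\R^n)$. By \eqref{eq:normalised}, the left-hand side converges to $\frac1n\int\partial_i\varphi\,d\Theta$, and the term containing $h^k$ tends to zero. The last term has absolute value at most $2(\int|\varphi|\,d\Theta_k)^{1/2}(\int|\varphi|\,d\Lambda_k)^{1/2}$. Therefore
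\[
\Big|\int\partial_i\varphi\,d\Theta\Big|\leq2n\Big(\int|\varphi|\,d\Theta\Big)^{1/2}\Big(\int|\varphi|\,d\Lambda\Big)^{1/2}.
\]
Taking $\varphi=\eta_\varepsilon(y-\cdot\,)$, we find that $\theta_\varepsilon=\Theta*\eta_\varepsilon$ satisfies
\[
|\partial_i\theta_\varepsilon|^2\leq4n^2\,\theta_\varepsilon\cdot(\Lambda*\eta_\varepsilon).
\]
For $\tau>0$, the smooth function $w=\sqrt{\theta_\varepsilon+\tau}-\sqrt\tau$ thus satisfies $0\leq w^2\leq\theta_\varepsilon$ and $|\partial_iw|^2\leq n^2\,\Lambda*\eta_\varepsilon$. It lies in $H^1(\R^n)$, and the Euclidean Sobolev inequality gives $\|w^2\|_{L^q}\leq C\Lambda(\R^n)$. Letting $\tau\to0$ shows that $\theta_\varepsilon$ is bounded in $L^q$. The claim follows on letting $\varepsilon\to0$.

Since $\chi_k=1$ on $3AB_k$, inequality \eqref{eq:chain} gives
\[
\Gamma_k(\varphi(f^k))(3AB_k)\leq\int|\nabla\varphi|^2\,d\Theta_k\qquad(\varphi\in C_c^\infty(\R^n)).
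\]
We can therefore put $u=\varphi(f^k)$ in \eqref{eq:PIk} and \eqref{eq:nash}, and pass to the limit. For all $\varphi\in C_c^\infty(\R^n)$ and $0<s\leq1$, we obtain
\begin{align}
\int|\varphi-\varphi_M|^2\,dM&\leq C\int|\nabla\varphi|^2\,\theta\,dy,\label{eq:limP}\\
\int\varphi^2\,dM'&\leq Cs\int|\nabla\varphi|^2\,\theta\,dy+Cs^{-D/2}\Big(\int|\varphi|\,dM\Big)^2,\label{eq:limN}
\end{align}
where $\varphi_M$ is the $M$-average of $\varphi$. The rest of the proof takes place in $\R^n$.
\end{step}

\begin{step}[The measure $M$ has no atoms]
Let $Q$ be a half-open cube of side $t$, and let $3Q$ be the concentric cube of side $3t$. Choose a smooth function $\varphi_Q$ supported in $3Q$, with $0\leq\varphi_Q\leq1$, $\varphi_Q=1$ on $Q$ and $|\nabla\varphi_Q|\leq C/t$. Since $1-1/q=2/n$, H\"older's inequality gives
\begin{equation}\label{eq:eQ}
e_Q:=\int|\nabla\varphi_Q|^2\,\theta\,dy\leq Ct^{-2}\,|3Q|^{2/n}\,\|\theta\|_{L^q(3Q)}\leq C\|\theta\|_{L^q(3Q)}.
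\end{equation}
Let $Q$ shrink to its centre $y$. Then $e_Q\to0$, and $\varphi_Q$ converges pointwise to the indicator function of $\{y\}$. By \eqref{eq:limP}, this indicator function is constant $M$-almost everywhere. As $M$ is not concentrated at $y$, it follows that $M(\{y\})=0$.

Thus $M$ is a finite measure without atoms. Consequently, the supremum $b(t)$ of $M(3Q)$ over all cubes $Q$ of side $t$ tends to zero as $t\to0$.
\end{step}

\begin{step}[Comparing the dimensions]
Tile $\R^n$ by half-open cubes $Q$ of side $t$, and put $b_Q=M(3Q)$. Every point lies in $3^n$ of the cubes $3Q$. Hence, using \eqref{eq:eQ},
\[
\sum_Qb_Q\leq C,\qquad\sum_Qe_Q^{\,q}\leq C,
\]
uniformly in $t$.

Fix $L\geq1$, and take $t$ so small that $Lb(t)\leq1$. If $b_Q>0$, apply \eqref{eq:limN} to $\varphi_Q$ with $s=(Lb_Q)^{2/D}$. This yields
\[
M'(Q)\leq C(Lb_Q)^{2/D}e_Q+\frac{C\,b_Q}{L}.
\]
The same inequality is trivial if $b_Q=0$, because $M'\leq M$. Sum over $Q$, and apply H\"older's inequality with the conjugate exponents $n/2$ and $q$. We obtain
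\[
1\leq M'(\R^n)\leq CL^{2/D}\Big(\sum_Qb_Q^{\,n/D}\Big)^{2/n}+\frac CL.
\]
Since $n>D$, we have
\[
\sum_Qb_Q^{\,n/D}\leq b(t)^{n/D-1}\sum_Qb_Q\longrightarrow0\qquad(t\to0).
\]
Therefore $1\leq C/L$. As $L$ was arbitrary, this is a contradiction. \qedhere
\end{step}
\end{proof}

\subsection{Heat kernel estimates}

Suppose that $(X,d)$ is proper and has more than one point. The measure $m$ is \emph{Ahlfors $\alpha$-regular} if $m(B(x,r))\asymp r^\alpha$ for all $x\in X$ and $0<r<\diam X$. The form satisfies \emph{sub-Gaussian estimates with walk dimension $\beta>1$} if it has a heat kernel $p_t$ and there are constants $C,c,\delta>0$ such that, for all $t>0$ and almost all $x,y$,
\begin{align*}
p_t(x,y)&\leq\frac{C}{m(B(x,t^{1/\beta}))}\exp\Big(-c\big(d(x,y)^\beta/t\big)^{1/(\beta-1)}\Big),\\
p_t(x,y)&\geq\frac{c}{m(B(x,t^{1/\beta}))}\qquad\text{if }d(x,y)\leq\delta t^{1/\beta}.
\end{align*}
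If $m$ is doubling, these estimates imply (PI) and (CS) with $\Psi(r)=r^\beta$. This is due to Andres--Barlow \cite{AB15} and Grigor'yan--Hu--Lau \cite{GHL15}, building on work of Barlow, Bass and Kumagai. A formulation that also covers bounded spaces is given in \cite[Section 2]{KM20}.

\begin{cor}\label{cor:HK}
If $m$ is Ahlfors $\alpha$-regular and $(\E,\F)$ satisfies sub-Gaussian estimates with walk dimension $\beta$, then $\dm\leq\max\{1,2\alpha/\beta\}$.
\end{cor}

\begin{proof}
With $\Psi(r)=r^\beta$, Ahlfors regularity gives $(\mathrm V_D)$ for $D=2\alpha/\beta$, and the heat kernel estimates give (PI) and (CS). Apply Theorem~\ref{thm:spectral}.
\end{proof}

\end{document}
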